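\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{mathptmx}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\Cg}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Rop}{Rop}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Gordian pairs of knots and local minima of ropelength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zupan showed that Gabai's width has local minima that are not global minima. We prove that the same phenomenon occurs for the ropelength of knots. There are a constant $\delta>0$ and infinitely many knots that can be tied in a rope of unit radius so that the rope is at least $1+\delta$ times as long as necessary, yet cannot be shortened without first being lengthened by a factor of $1+\delta$. A knot can have any prescribed number of such local minima of different lengths. In particular, there are Gordian pairs of knots: isotopic closed ropes of equal length that cannot be deformed into one another with length and thickness preserved.
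\end{abstract}

\maketitle

\section{Introduction}

For any measure of the complexity of a knot's position, one wants to know whether a position can always be simplified without first being made worse. Goeritz \cite{goeritz} showed that this fails for the number of crossings. Schultens \cite{complex} raised the question for width, and Zupan \cite{zupan} answered it by finding local minima of the width complex that are not global minima. For a physical knot, the natural complexity is \emph{ropelength}, the length of a rope of unit radius in the given position. The corresponding questions are these: \\

\noindent \textbf{Question A.} \emph{Can ropelength have a local minimum that is not a global minimum within a knot type?} \\

\noindent \textbf{Question B.} \emph{Can two closed ropes with the same length, thickness and knot type fail to be isotopic through ropes of that length and thickness?} \\

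For links, a good deal is known. Coward and Hass \cite{CH} found a split link that cannot be split while each component keeps its length. Kusner and Kusner \cite{KK} found two tight positions of a link that cannot be joined even if the components trade length. Ayala and Hass \cite{AH} constructed Gordian unlinks, and Bauermeister \cite{bauer} found non-global local minima for links in the Gehring ropelength problem. For knots there is numerical evidence \cite{PPS}, there are critical positions other than minima \cite{CEFM}, and Ayala \cite{ayala} treats a model in which the rope is thinner than its least radius of curvature. To our knowledge both questions have remained open for knots in the standard model; see \cite{ozawa} for a recent account. A link offers closed components whose lengths can be estimated separately. A knot does not, since rope can slide from any part of it to any other.

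We answer both questions affirmatively. Theorem \ref{main} gives, for each $q$, a number $\delta>0$ and infinitely many knots with $q$ non-global local minima. Their lengths differ from one another and from the global minimum by factors of at least $1+\delta$, and none of them can be shortened without first being lengthened by that factor. Thus the barriers are proportional to the length of the whole rope. The knots can be chosen to have any given connected summand. They are large and nontrivial, and we do not settle whether the unknot has such local minima. The constant $\delta$ comes from a compactness argument and is not explicit.

The idea is to weave a single rope into a solid material. We use an asymptotically optimal weave, whose form we never need to know, to build a hollow cage and a small solid tethered to its outer face. We show that in every nearly shortest position of the resulting knot, the material can neither tear nor overlap itself. If the small solid starts inside the cage, it stays there, and its tether stays long. The main topological step is Lemma \ref{trace}, which recovers the threads of the weave, with no loss in length, from an arbitrary position of the knot.

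We borrow several standard techniques: meridional compression \cite{menasco}, the wire routing of Kolmogorov and Barzdin \cite{KB}, Kuiper's corrugations \cite{kuiper}, the blow-up method for lower bounds \cite{FM}, and the use of degree to study interpenetration in elasticity \cite{ball}.

\section{Definitions}

A $C^1$ link $\gamma\subset\R^3$ is \emph{$r$-thick} if its open normal disks of radius $r$ are pairwise disjoint. Equivalently, its reach is at least $r$ \cite{CKS}, which by \cite[Theorem 4.18]{federer} means that
\begin{equation}\label{fed}
\dist(y-x,T_x\gamma)\le |y-x|^2/2r\qquad\text{for all }x,y\in\gamma.
\end{equation}
Write $|Y|$ for the volume of a set $Y$ and $Y_r$ for its $r$-neighborhood. The volume formula for tubes gives
\begin{equation}\label{tube}
\pi r^2\len(\gamma\cap Y)\le |Y_r|.
\end{equation}

For a knot type $K$, let $\K(L)$ be the space of $1$-thick curves of type $K$ and length at most $L$, up to translation, with the $C^1$ topology. This space is compact \cite{CKS}. The least $L$ for which it is nonempty is the ropelength $\Rop(K)$.

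\begin{defn}
Two $1$-thick curves of the same knot type and the same length form a \emph{Gordian pair} if they are not isotopic through $1$-thick curves of that length.
\end{defn}

The material from which we build our knots is defined by an extremal problem.

\begin{defn}
An \emph{$\e$-weave of order $N\ge1/\e$} consists of a parallelepiped $x_0+\xi([0,1]^3)$ of diameter at least one, where $\xi\in GL_3(\R)$, and three families of $N$ arcs contained in it. The $3N$ arcs are disjoint subarcs of a $1$-thick link. Each arc in the $l$th family joins the faces corresponding to $x_l=0$ and $x_l=1$, and its endpoints differ by $\xi(e_l+v)$ for some $|v|\le\e$. The \emph{cost} of the weave is the total length of its arcs divided by $N^{3/2}$.
\end{defn}

Let $\mu_\e$ be the infimum of the costs of $\e$-weaves. It is nondecreasing as $\e$ decreases, and we set $\mu=\lim_{\e\to0}\mu_\e$.

\begin{lemma}\label{weave}
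We have $0<\mu\le12$. There are $\e_k$-weaves of even orders $N_k$, with $\e_k\to0$ and costs tending to $\mu$, such that $\xi_k/\sqrt{N_k}$ converges to a matrix $\Xi$ satisfying
\[ \sum_l|\Xi e_l|\le\mu,\qquad |\det\Xi|\ge\pi\mu .\]
\end{lemma}
\begin{proof}
The lines $(t,4a,4b+2)$, $(4b+2,t,4a)$ and $(4a,4b+2,t)$, for $a,b\in\Z$, are at mutual distance at least $2$. A cube of side $4k$ cuts from them a weave of order $k^2$ and length $12k^3$. Thus $\mu\le12$.

Consider a weave with cost at most $13$ and $\e$ small. Let $L$ be its length and $D=\max|\xi e_l|\ge1/3$. Then $L\ge ND/2$, so $D\le26\sqrt N$. By \eqref{tube},
\[ \pi ND/2\le\pi L\le|\det\xi|+CD^2\le C'D^3 .\]
Hence $D$ is comparable to $\sqrt N$ and the cost is bounded below. Take a minimizing sequence, discard one arc from each family if the order is odd, and pass to a subsequence. The two inequalities are the limits of the endpoint condition and the volume bound.
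\end{proof}

We fix this sequence of weaves and the matrix $\Xi$ for the rest of the paper.

\section{Ties}

We need a way to bind two strands of a knot together that survives every isotopy.

\begin{defn}
A \emph{tie} of an oriented knot $K\subset S^3$ is a pair $(X,D)$. Here $X$ is the exterior of a solid torus that is knotted as a trefoil and contains $K$, and $D$ is a meridian disk of this solid torus meeting $K$ in two points of the same sign. These points are the \emph{marks} of the tie. In a \emph{system of ties} the sets $X_j\cup D_j$ are pairwise disjoint.
\end{defn}

To make a tie, run two strands in parallel through a trefoil-knotted hole in a small ball. The rest of the ball is $X$. A system of ties determines a directed $4$-valent graph $G$, whose vertices are the ties and whose edges are the arcs of $K$ between consecutive marks.

In this section, homology has coefficients in the complex line on which a meridian of $K$ acts by $e^{\pi\ii/6}$. The meridian of $X_j$ acts by $e^{\pi\ii/3}$, a root of the Alexander polynomial of the trefoil. So $H_1(X_j)$ is one-dimensional, while $\partial X_j$ is acyclic. By the Mayer--Vietoris sequence, the spaces $H_1(X_j)$ map to linearly independent lines $H_j\subset H_1(S^3-K)$. We say that a set $U$ \emph{carries} the tie $j$ if $H_j$ lies in the image of $H_1(U-K)$.

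The next lemma says that, with few exceptions, $K$ visits the places that carry its ties, and does so in the correct order.

\begin{lemma}\label{trace}
Let $d\ge4$. Suppose that $G$ has more than $2f$ vertices and no edge cut of size two, and that every edge cut of size less than $d$ has at most $f$ vertices on one side. Let $W_1,\dots,W_p$ be disjoint closed balls whose boundaries meet $K$ transversely in $P$ points in all, and let $W_0$ be the closure of their complement. Then we can give each tie, together with its marks, a color $c\in\{0,\dots,p\}$, and declare at most $2P$ edges of $G$ to be \emph{bad}, so that the following hold.
\begin{enumerate}
\item[(a)] Each tie of color $c$ is carried by $W_c$.
\item[(b)] All ties on a directed cycle without bad edges have the same color. We call the ties on such cycles \emph{regular}.
\item[(c)] There are at most $fP$ exceptional ties, and at most $1+4P/d$ disjoint exceptional arcs of $K$, with the following property. Consider the marks of the regular, unexceptional ties. Those in any one exceptional arc have the same color. Those outside the exceptional arcs can be sent to points $s(m)\in K\cap\partial W_{c(m)}$ by a map $s$ that weakly preserves cyclic order.
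\end{enumerate}
\end{lemma}
\begin{proof}
Let $F=\partial W_0$, and color each complementary region by its index. We may assume that $F$ is in general position with respect to the ties. We first modify $F$ by compressions disjoint from $K$, isotopies fixing $K$, and deletions of spheres disjoint from $K$, carrying the colors along. Every component remains a sphere, and a sphere descended from $\partial W_c$ has colors $0$ and $c$ on its two sides. Up to isotopy, the part of $S^3-K$ of a given color only shrinks or gains $2$- and $3$-handles. So the image of its first homology never grows.

Compress $F$ to remove the circles of $F\cap\partial X_j$ that are inessential in $\partial X_j$. The remaining circles lie on spheres, so they are unknotted and must be meridians. Now compress $F\cap X_j$ inside $X_j$. The essential surfaces in the trefoil exterior have boundary slope $0$ or $\pm6$ \cite{HT}. Hence only boundary-parallel annuli remain, and we push them out of $X_j$. Finally, compress away the circles of $F\cap D_j$ that enclose no mark, and delete all spheres missing $K$. Give the tie $j$ the color of the region containing $X_j$. This proves (a).

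Next, compress along each circle of $F\cap D_j$ that encloses exactly one mark, innermost first. Each such \emph{meridional compression} splits a sphere in two. It creates two new punctures, which bound a short interval of $K$ around the mark. These intervals are nested or disjoint, and contain none of the $P$ original punctures. Afterwards the two marks of each tie can be joined by an arc in $D_j-F$, which we call a \emph{rung}. Writing $p(\Sigma)$ for the number of punctures of a sphere, we have
\begin{equation}\label{euler}
\sum_{\Sigma\subset F}\bigl(p(\Sigma)-2\bigr)\le P,
\end{equation}
since meridional compression preserves the sum. All its terms are even and nonnegative. So the spheres with $p(\Sigma)\ge4$ have at most $2P$ punctures in all. The edges containing these punctures are the bad edges.

A sphere with two punctures does not separate the rungs, as $G$ has no cut of size two. Let $z$ be a directed cycle without bad edges, realized in the union of $K$ and the rungs. No sphere separates two of its rungs. Suppose that $F$ meets $D_j$ for some tie $j$ on $z$. A circle of intersection encloses the rung, so it links $K$ twice and $z$ once. Its sphere therefore has at least four punctures and meets $z$, a contradiction. Thus all the sets $X_j\cup D_j$ along $z$ lie in one region. This proves (b), and shows that the marks of a regular tie lie in a region of their own color.

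Call a sphere \emph{minor} if it bounds a ball containing at most $f$ rungs, and \emph{major} otherwise. Since there are more than $2f$ rungs, these minor balls are nested or disjoint. They contain no major spheres. A minor ball whose boundary has two punctures contains no rungs, so by \eqref{euler} the minor balls contain at most $fP$ rungs. Their ties are the exceptional ones. A major sphere has at least $d$ punctures, so the number $M$ of major spheres is at most $P/(d-2)\le2P/d$.

Place all the punctures on the core of the annulus $K\times[-1,1]$, and draw the following arcs.
\begin{itemize}
\item Below the core, join the two punctures created by each meridional compression, and join each original puncture to the bottom boundary.
\item Above the core, join the ends of each interval in which $K$ meets a minor ball, and join each puncture of a major sphere to the top boundary.
\end{itemize}
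By the nesting properties above, the arcs can be drawn with disjoint interiors. Each puncture meets one arc from above and one from below, so together they form a properly embedded $1$-manifold. Its spanning arcs match some punctures of major spheres with original punctures, preserving cyclic order. All the punctures on one component belong to spheres descended from the same $\partial W_c$.

The spheres and the meridional compressions are the vertices and edges of a forest. A component with both ends on the top boundary traces a nonempty trail in this forest, hence a path between two distinct major spheres. Different components use different edges. If there were $M$ or more such paths, with $M>0$, some of them would form a closed trail. So at most $2M$ punctures of major spheres are unmatched.

The punctures of major spheres divide $K$ into arcs. Call an arc exceptional if its terminal point is unmatched; if $M=0$, regard all of $K$ as one exceptional arc. The points of any one arc that are outside the minor balls lie in a single region, and the terminal point of the arc is on the boundary of that region. For a mark $m$ in an unexceptional arc, let $s(m)$ be the original puncture matched with the terminal point. This proves (c).
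\end{proof}

We will apply this to the cubes of a grid.

\begin{lemma}\label{cubes}
Let $\gamma$ be an $r$-thick knot with a system of ties. The following hold with an absolute constant $C$.
\begin{enumerate}
\item[(a)] A ball of radius $t\ge r$ carries at most $C(t/r)^3$ ties.
\item[(b)] For any $h>0$, the balls in Lemma \ref{trace} can be taken to be slightly shrunken cubes of a grid of mesh $h$, in such a way that $P\le6\len(\gamma)/h$ and $W_0$ carries at most $CP$ ties.
\item[(c)] For these cubes, at most $CP$ ties are carried both by a cube and by a ball of radius $h$ disjoint from that cube.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Push the complement of $\gamma$ in the ball radially to distance at least $r/2$ from $\gamma$. The result lies in a union of $O((t/r)^3)$ lattice cubes of side $r/10$ that miss $\gamma$. This bounds the dimension of the image in homology.

(b) By averaging, some translate of the grid has edges disjoint from $\gamma$ and faces meeting $\gamma$ transversely at most $3\len(\gamma)/h$ times. Slightly shrink all its cubes in a large box around $\gamma$. Then $W_0-\gamma$ is homotopy equivalent to the complement of the graph that joins each crossing point to the centers of the two adjacent cubes. This graph has $P$ straight segments. Sweeping by generic parallel planes shows that the fundamental group of its complement has $O(P)$ generators.

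(c) Let $U$ be a union of some of the cubes. If both $U$ and its complement carry $j$, then by Mayer--Vietoris $H_j$ lies in the image of $H_1(\partial U-\gamma)$, which has dimension at most $P$. Now put each cube in $U$ independently with probability $1/2$. A ball of radius $h$ meets at most $27$ cubes, so each tie in question is carried by both sets with probability at least $2^{-28}$.
\end{proof}

\section{A knot woven into a cage}

To join copies of a weave together we need room between them. Since thickness bounds curvature, stretching in one direction does not provide it. For an invertible matrix $M$ with least and greatest singular values $\sigma_-$ and $\sigma_+$, put $g(M)=\sigma_-^2/\sigma_+$. By \eqref{fed}, $M$ takes $r$-thick curves to $g(M)r$-thick curves. Also $g(MM')\ge g(M)g(M')$. Call the faces of the parallelepipeds of the lattice $\Xi\Z^3$ \emph{walls}.

\begin{lemma}\label{room}
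For any $\e,\tau>0$ there is a diffeomorphism $\Phi$ of $\R^3$ that commutes with the translations in $\Xi\Z^3$ and is the identity outside the $\e$-neighborhood of the walls, such that $g(D\Phi)\ge1-\e$ everywhere and $g(D\Phi)>1/\tau$ on the walls.
\end{lemma}
\begin{proof}
Consider one plane of walls, with unit normal $e$. Let $v$ be a unit vector in the plane whose inner products with the lattice of the plane form a discrete set; such vectors are dense in the unit circle. For small $\eta>0$, define $\alpha\colon\R\to\mathbb C$ by $\alpha(0)=0$ and $\alpha'(s)=(1+\eta)e^{\ii t\cos s}$, where $t=O(\sqrt\eta)$ is chosen so that $\alpha'$ has mean $1$. Let $s,z$ be coordinates along $v,e$, and let $\chi$ be a fixed cutoff function equal to $1$ near $0$. Let $\Psi_v$ fix the third coordinate and send $s+\ii z$ to
\[ s+\ii z+\chi(z)\Bigl(\alpha(s)-s+\ii z\bigl((1+\eta)^{-1/2}\alpha'(s)-1\bigr)\Bigr).\]
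Then $D\Psi_v=I+O(\sqrt\eta)$ everywhere. On the plane, $D\Psi_v$ stretches $v$ by $1+\eta$ and $e$ by $(1+\eta)^{1/2}$, and then rotates by $O(\sqrt\eta)$. Conjugating by a suitable dilation makes $\Psi_v$ periodic under the lattice of the plane, with support in as thin a slab as we like.

Choose a second such vector $v'$ within $\sqrt\eta$ of perpendicular to $v$. Put $\Psi=\Psi_v\circ\Psi_{v'}$, with the second factor at a much smaller scale. On the plane, $D\Psi$ is a rotation times $(1+\eta)I+O(\eta^{3/2})$. So $g(D\Psi)\ge1-O(\sqrt\eta)$ everywhere, and $g(D\Psi)\ge1+\eta/2$ on some slab about the plane.

Now compose rescaled copies $\Psi_1\circ\dots\circ\Psi_k$, with each $\Psi_{j+1}$ supported in the slab where $g(D\Psi_j)\ge1+\eta/2$. In the chain rule, every nontrivial factor except the first one applied has $g\ge1+\eta/2$. The composition thus has $g\ge1-O(\sqrt\eta)$ everywhere and $g\ge(1+\eta/2)^k$ on the plane. Repeat it periodically on all parallel walls. Finally, compose the maps for the three families of walls, again at successively much smaller scales.
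\end{proof}

We now describe the shape to be woven. Fix $q\ge1$. For $0<w<1/2$, let
\[ B=(-2,2)^3-[-1,1]^3,\qquad B^w=B-\bigl([-w,w]^2\times[1,2]\bigr).\]
Thus $B^w$ is a cage with a narrow tunnel through its roof. Let $A_1,\dots,A_q$ be open coordinate cubes of side $a<1$ with disjoint closures, standing on the part $x_1>1$ of the top face of $B$. Take $a$ so small that the diameter of $\Xi A_i$ is less than $\dist(0,\Xi B)$. In the middle of the base of $A_i$ choose an open square \emph{window} $S_i$ of side $w_i<a$. Put
\[ \Omega=B^w\cup A_1\cup\dots\cup A_q,\qquad\Omega^+=\Omega\cup S_1\cup\dots\cup S_q .\]
All coordinates are taken rational, and $n$ ranges over multiples of their common denominator. Divide $\Omega$ into cubes of side $1/n$. The \emph{blocks} are these cubes, except for those in the bottom layer of each $A_i$. Two blocks are \emph{adjacent} if they share a face.

A \emph{marking} of a curve $\gamma$ by a knot $K$ is a homeomorphism $(S^3,K)\to(S^3,\gamma)$. It transports a system of ties from $K$ to $\gamma$.

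\begin{prop}\label{build}
There are $c_0,C_0>0$, depending only on $\Xi$, with the following property. Suppose $w_i\le c_0w$ for all $i$, and let $\e>0$ and a knot $J$ be given. Then there is an $N$ such that for all large $n$ there is an oriented knot $K_n$, having $J$ as a summand, with a system of ties satisfying:
\begin{enumerate}
\item[(K1)] Each block has a \emph{binder}, a directed cycle in $G$ with at most $3N+6$ vertices, which we call the ties of the block. The binders are edge-disjoint and cover all vertices. Binders of adjacent blocks share a vertex.
\item[(K2)] Along each maximal straight line of adjacent blocks run $N$ arcs of $K_n$, called \emph{rows}. All rows are disjoint. The marks on a row belong, in order, to the blocks of its line other than the first and last, one to each. If the line ends at a window, at least $c_0N$ of its rows continue along $K_n$, through just two further marks, into rows of the line across the window.
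\item[(K3)] $G$ has no edge cut of size two. For each $d$ there is an $f$ such that, for large $n$, every edge cut of size less than $d$ has at most $f$ vertices on one side.
\item[(K4)] Put $r=1/(n\sqrt N)$ and $E(\gamma)=r^2\len(\gamma)$. There are marked $r$-thick curves $\gamma^0,\dots,\gamma^q$ isotopic to $K_n$ with
\[ E(\gamma^0)\le\mu|\Omega|+\e,\qquad E(\gamma^i)\le\mu|\Omega|+\e+C_0w_i^2 .\]
In $\gamma^i$, for $i\ge1$, the ties of the block at $x\in B^w\cup A_i$ lie within $O(1/n)$ of $\lambda v_i(x)$. Here $\lambda\in[1,1+\e]$ is a constant, $v_i=\Xi$ on $B$, and on $A_i$ the map $v_i$ is $\Xi$ followed by a rigid motion into $\Xi((-1,1)^3)$.
\end{enumerate}
\end{prop}
\begin{proof}
Take the $k$th weave of Lemma \ref{weave}, with $k$ large, and put $N=N_k$ and $\theta=\e_k^{1/4}$. Until the last step we work at unit thickness, representing each block by a translate of $\sqrt N\,\Xi([0,1]^3)$. Implied constants are independent of $k$ and $n$. After a linear change that tends to the identity as $k\to\infty$, the weave occupies the concentric copy of a block scaled by $1-\theta$, and is $(1-o(1))$-thick. Place it in every block. \\

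\textbf{Step 1}: \emph{Joining the arcs.} Join the terminal point of each arc to the initial point of its copy in the next block, as follows. In the coordinates given by $\Xi$, run straight across the gap to some integer level, then parallel to each of the other two axes in turn, and then straight across again. The two lateral legs have length $O(\e_k\sqrt N)$. By \eqref{tube}, a unit ball contains boundedly many endpoints. So in projection to the wall, each lateral leg comes within distance one of $O(1+\e_k\sqrt N)$ parallel legs. This is much less than the number $\theta\sqrt N$ of levels, so we can greedily assign different levels to any two paths that conflict in this way.

Next select an even number, at least $c_0N$, of the arcs in the third family, so that the lines parallel to $\Xi e_3$ through their initial points are at mutual distance at least $2$ and at distance at least $c_0\sqrt N$ from the side faces of the block. The bounded density of endpoints allows this if $c_0$ is small. Above each window, carry the selected strands across the empty layer along these lines.

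On each face where ends remain, order them along a path that snakes over the face at unit spacing, and join them in consecutive pairs along that path. The arcs now form closed \emph{row loops}. For each block add a binder, a loop of length $O(N)$ that snakes over its faces. It passes once through the initial point of each of the $3N$ arcs of the block, and meets the binder of each adjacent block once.

We have a $4$-valent graph $G$, mapped to $\R^3$, and we direct it by orienting each loop. Apart from the straight strands above the windows, the added paths lie within $o(\sqrt N)$ of the walls and have length $o(N^{3/2})$ per block. Any unit ball meets boundedly many of their segments. \\

\textbf{Step 2}: \emph{Making a knot.} Within a bounded distance of the added paths, approximate the graph by a polygonal one with short edges. Choose its vertices one at a time from a fixed fine lattice, so that no four nearby vertices are coplanar. This is possible because each choice is constrained by boundedly many earlier ones. Only finitely many local pictures occur up to translation, and all are embedded. Round the corners, and blend back into the original arcs away from the added paths.

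In a small ball about each $4$-valent vertex, insert a tie. We may join the incoming ends to the outgoing ends either as they were or with the pairing exchanged, and an exchange between different components merges them. Make exchanges along a spanning tree of the loops, using only vertices common to two binders and vertices on arcs at whose end a row loop turns around. The result is a single oriented knot satisfying (K1) and (K2). Tie a small copy of $J$ in one binder. The knot is $\tau$-thick for some $\tau>0$ independent of $k$ and $n$.

To check (K3), note that an edge cut meets each binder and each row loop in an even number of edges. A cut of size less than $d$ breaks fewer than $d$ loops. Adjacent unbroken binders lie on the same side. So in each component of $\Omega$, all but boundedly many binders lie on one side, and unbroken row loops through the windows show that this side is the same for all components. A cut of size two would break just one loop, leaving all unbroken binders on one side. Each vertex of a broken binder would lie on an unbroken loop meeting another binder, and so be on that side too. Hence there is no such cut. \\

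\textbf{Step 3}: \emph{Restoring the thickness.} Take $\Phi$ from Lemma \ref{room} for this $\tau$ and a small $\e'$ in place of $\e$. Since $\tau$ does not depend on $k$, we can fix $\Phi$ and then let $k$ be large. Apply the map $x\mapsto\sqrt N\,\Phi(x/\sqrt N)$, whose second derivative tends to zero.

Inequality \eqref{fed} with $r\le1$ is automatic for image points at distance at least $2$. Closer points have preimages at distance at most $3$, and for those the inequality holds with the local thickness multiplied by $g(D\Phi)-o(1)$. Near the modified parts this factor is at least $1/\tau$. Elsewhere the local thickness was already $1-o(1)$. So the image is $(1-2\e')$-thick.

Let $Z$ be the part of the $\e'$-neighborhood of the walls lying in one period. By \eqref{tube}, the parts of the original arcs in this zone have image length at most $(C\int_Z|D\Phi|+o(1))N^{3/2}$ per block. All singular values of $D\Phi$ are at least $1-\e'$, so
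\[ \int_Z|D\Phi|\le C\int_Z\det D\Phi=C|Z|=O(\e').\]
The added and modified parts still have length $o(N^{3/2})$ per block, and the layers above the windows contain only $O(n^2)$ cubes. Dilating by $\lambda r$, where $\lambda=(1-2\e')^{-1}$, gives an $r$-thick curve $\gamma^0$ with $E(\gamma^0)\le\mu|\Omega|+O(\e')$. \\

\textbf{Step 4}: \emph{Entering the cage.} The part of $\gamma^0$ woven on $A_i$ is attached to the rest by a bundle of at most $w_i^2/r^2$ strands. In the middle of the empty layer these are straight and parallel to $\Xi e_3$. Cut the bundle there and lengthen it. It rises above all the $A_j$, makes a half-turn along coaxial semicircles, and descends along the axis of the tunnel to the origin. Carry the part woven on $A_i$ rigidly to the end of the bundle. For $c_0$ small the bundle fits in the tunnel, and by the choice of $a$ the woven part fits in the cavity.

The resulting curve $\gamma^i$ is $r$-thick, and each strand has gained a bounded length. It is isotopic to $\gamma^0$: shrink the woven part until it fits through the tunnel, retract the bundle, and expand it again. This proves (K4).
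\end{proof}

\section{Limits of thick positions}

Fix the data of Proposition \ref{build}, including $N$, and let $n\to\infty$. Constants in this section may depend on these data. A \emph{position} is an $r$-thick curve $\gamma$ isotopic to $K_n$ with $E(\gamma)\le\mu|\Omega|+1$. We describe a marked position by recording where its blocks are.

\begin{defn}
An \emph{$h$-placement} of a marked position is a map $u\colon\Omega\to\R^3$, constant on blocks, such that for all but $hn^3$ blocks, every tie of the block is carried by the ball of radius $h$ about the value of $u$ there.
\end{defn}

We measure the distance between maps by $\int\min(1,|u-u'|)\,dx$, which metrizes convergence in measure.

\begin{lemma}\label{place}
There is a sequence $h_n\to0$, with $nh_n\to\infty$, such that the following hold for large $n$, uniformly over all marked positions $\gamma$.
\begin{enumerate}
\item[(a)] There are an $h_n$-placement $u$ and a map $s$ from the marks to $\gamma$, weakly preserving cyclic order, such that for all but $o(n^3)$ marks $m$ on rows, $s(m)$ is within $h_n$ of the value of $u$ on the block of $m$.
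\item[(b)] Any two $h_n$-placements are at distance $o(1)$.
\item[(c)] The curve $\gamma$ has a neighborhood, independent of the marking, such that the markings of any position in it correspond bijectively to those of $\gamma$, and corresponding marked positions have a common $h_n$-placement.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a small $h$ and put $d=\lceil h^{-2}\rceil$. For large $n$, (K3) lets us apply Lemma \ref{trace} to the cubes of Lemma \ref{cubes}, and $P\le Cn^2/h$. Call a block regular if its binder has no bad edge. Such a block has a color, and adjacent regular blocks have the same color. All but $2P$ blocks are regular, and at most $CP$ regular blocks have color $0$. Send each other regular block to the center of its cube. For large $n$ this gives an $h$-placement $u$.

By Lemma \ref{cubes}(c), any other $h$-placement is within $2h$ of $u$ on all but $hn^3+CP$ blocks. Every curve $C^1$-close to $\gamma$ is the image of $\gamma$ under a homeomorphism preserving each cube, which gives (c).

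To estimate the number of marks on which Lemma \ref{trace} fails to define $s$, group the blocks into cubical \emph{cells} of $k^3$ blocks, where $k=\lfloor h^{4/3}n\rfloor$. We ignore the $O(kn^2)$ blocks near $\partial\Omega$ that are left over. Suppose a cell has $b$ irregular blocks. Join two random blocks in it by changing their three coordinates in turn. This path meets an irregular block with probability at most $3b/k^2$. So all but $3bk$ blocks of the cell are regular and of a single color.

Call a block \emph{typical} if it is regular, has nonzero color, and shares its color with more than half the blocks of its cell. The number of atypical blocks is at most
\[ C(kP+kn^2)\le Ch^{1/3}n^3.\]
By Lemma \ref{cubes}(a), at most $Ch^3n^3$ blocks have a given nonzero color, so that color has a majority in at most $C/h$ cells. Hence a row passes through at most $Ck/h\le Ch^{1/3}n$ typical blocks of any one color.

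There are $O(n^2)$ rows, and at most $2+8P/d\le Chn^2$ of them contain an endpoint of an exceptional arc. Every other row meets at most one exceptional arc. It follows that $s(m)$ is defined, and lies on the cube assigned to the block of $m$, for all but $Ch^{1/3}n^3+2fP$ marks on rows. Extend $s$ monotonically to all marks. For fixed $h$ we have $fP=o(n^3)$, and $C$ does not depend on $h$. The lemma follows on letting $h=h_n$ tend to zero slowly enough.
\end{proof}

From now on, placement means $h_n$-placement. We use the following standard facts about maps of bounded variation \cite{AFP}. Variation is lower semicontinuous, and bounded sets in $BV$ are precompact in $L^1$. A $BV$ map is approximately differentiable almost everywhere, and agrees with a Lipschitz map outside a set of arbitrarily small measure. We write $D_lu$ for the distributional partial derivatives and $\nabla u$ for the approximate derivative.

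\begin{defn}
A \emph{state} is a map $u\in BV_{\rm loc}(\Omega^+;\R^3)$ together with a finite measure $\nu$ on $\Omega^+$ such that
\begin{enumerate}
\item[(S1)] $\nu\ge\sum_l|D_lu|$ on $\Omega$, and $\nu\ge c_0|D_3u|$ on $\Omega^+$;
\item[(S2)] $\nu\ge\mu\,dx$;
\item[(S3)] $\pi\mu\,|u^{-1}(Y)|\le|Y|$ for every Borel set $Y\subset\R^3$.
\end{enumerate}
Its \emph{excess} is $\nu(\Omega^+)-\mu|\Omega|$.
\end{defn}

This definition does not involve $N$.

\begin{prop}\label{limit}
Let $\gamma_n$ be marked positions, for infinitely many $n$, with placements $u_n$. After translating and passing to a subsequence, the $u_n$ converge in measure to the map $u$ of a state with $\nu(\Omega^+)\le\liminf E(\gamma_n)$.
\end{prop}
\begin{proof}
Take $s$ from Lemma \ref{place}; by part (b), it agrees with the given placement up to $o(1)$ at all but $o(n^3)$ marks on rows. Regard rows that continue across a window as single rows. For consecutive marks $m,m'$ on a row, consider the arc of $\gamma_n$ from $s(m)$ to $s(m')$. These arcs have disjoint interiors. Let $\nu_n$ place $r^2$ times the length of each arc at the center of the block of $m$. Pass to a subsequence so that $\nu_n\to\nu$ vaguely on $\Omega^+$. \\

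\textbf{Claim 1}: \emph{A subsequence of the $u_n$ converges to a map satisfying} (S1). Number the rows of each line from $1$ to $N$, with those crossing a window first. Let $y_{l,b}$ be the map whose value on a block is $s(m)$, where $m$ is the mark there of the $b$th row in direction $e_l$. On cubes without such a mark, use the neighboring value along the line. Then $y_{l,b}-u_n\to0$ in measure. Each jump of $y_{l,b}$ in direction $e_l$ occurs across a face of area $n^{-2}$ and is at most the length of the corresponding arc. Since $r^2=1/(Nn^2)$, the measure $N^{-1}\sum_{l,b}|D_ly_{l,b}|$ is bounded on $\Omega$ by $\nu_n$, up to displacements of $O(1/n)$. The same holds across the windows for the rows that cross them.

For each direction $e_l$, then, $u_n$ is asymptotic in measure to a map whose variation in that direction is bounded. This controls small translations of $u_n$ in measure. Since $\Omega^+$ is connected, it also shows that the $u_n$ are bounded in measure after subtracting constants. The Fr\'echet--Kolmogorov criterion, applied to truncations, gives a subsequential limit $u$. Lower semicontinuity for the truncated $y_{l,b}$ and the Poincar\'e inequality give $u\in BV_{\rm loc}$ and (S1). \\

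\textbf{Claim 2}: \emph{$\nabla u$ is invertible almost everywhere.} By Lemma \ref{cubes}(a), $u_n$ sends at most $C(t+h_n)^3n^3+h_nn^3$ blocks into any ball of radius $t$. Hence $u$ pulls back null sets to null sets. By the area formula, each Lipschitz piece of $u$ sends the set where its derivative is singular to a null set. \\

For a row $R$ in direction $e_l$, let $\sigma_R$ be the measure on the $x_l$-axis that records the lengths of its arcs at the coordinates of their blocks. These measures are supported in a fixed interval $T$. Given $\rho,\eta,\kappa>0$, say that $R$ \emph{jumps} near $t\in T$ if some closed interval of length $\eta\rho$ in $[t-2\rho,t+2\rho]$ has $\sigma_R$-measure at least $\kappa\rho$. \\

\textbf{Claim 3}: \emph{Along a subsequence, the proportion of pairs $(R,t)$ for which $R$ jumps near $t$ has upper limit at most $C\eta/\kappa$, as first $n\to\infty$ and then $\rho\to0$.} The average mass of $\sigma_R$ is bounded, so we may assume that the distribution of $\sigma_R$, for a random row, converges to that of a random measure $\sigma$ of bounded average mass. Jumping is a closed condition on $(\sigma,t)$, so it suffices to bound its probability for $\sigma$. If the distribution function of $\sigma$ is differentiable at $t$, the intervals in question have measure $\sigma'(t)\eta\rho+o(\rho)$. So for small $\rho$ there is no jump near $t$ unless $\sigma'(t)\ge\kappa/\eta$, an event of probability at most $C\eta/\kappa$. \\

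We can now find weaves in $\gamma_n$. Given $\e>0$, choose $M\ge1$ such that $|\nabla u|$ and $|(\nabla u)^{-1}|$ are at most $M$ outside a set of measure $\e$. Put $\kappa=\e/(100M)$ and $\eta=\kappa\e^2/M$. Consider the cubes $Q\subset\Omega$ of a grid of small mesh $\rho$. By approximate differentiability, all but a proportion $C\e$ of them have an affine map $\alpha_Q$, whose derivative and its inverse are bounded by $M$, with $|u-\alpha_Q|<\kappa\rho$ outside a proportion $\eta\e/100$ of $Q$. For large $n$, each $y_{l,b}$ is then within $2\kappa\rho$ of $\alpha_Q$ outside a proportion $\eta\e/50$ of $Q$.

By Claim 3, we may discard a further proportion $C\e$ of the cubes so that, in each remaining $Q$ and each direction, all but a proportion $\e/4$ of the rows through $Q$ have two properties:
\begin{itemize}
\item every stretch of length $\eta\rho$ in $Q$ contains a mark $m$ for which $s(m)$ is within $2\kappa\rho+o(1)$ of the image of its block under $\alpha_Q$;
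\item every such stretch corresponds to an arc of $\gamma_n$ shorter than $\kappa\rho$.
\end{itemize}
For these rows, the whole arc of $\gamma_n$ corresponding to $Q$ follows the image under $\alpha_Q$ of its line to within $5\kappa\rho$. In the coordinates of $\alpha_Q$ the error is at most $\e\rho/20$. Discard the rows within $\e\rho/10$ of the side faces of $Q$. Let $Q'$ be $Q$ shrunk by $\e\rho/20$ on each side, and trim the remaining arcs so that they cross $\alpha_Q(Q')$. After dilation by $1/r$, we obtain an $\e$-weave of order at least $(1-\e)\rho^2/r^2$. The length $L_Q$ of its arcs in $\gamma_n$ therefore satisfies
\[ r^2L_Q\ge\mu_\e(1-\e)^{3/2}|Q| .\]

Summing over the cubes in any box of $\Omega$ and letting $n\to\infty$, $\rho\to0$ and $\e\to0$ gives (S2). For (S3), let $Y$ be compact, and sum over the remaining cubes that meet $u^{-1}(Y)$ in more than a proportion $\e$. Their total volume is at least $|u^{-1}(Y)|-C\e$, and their weaves lie within $CM\rho$ of $Y$. Inequality \eqref{tube} gives (S3) in the limit, and the case of Borel sets follows by regularity.
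\end{proof}

\section{The cage cannot be opened}

Fix $i$. Call a locally Lipschitz map $u\colon B\cup A_i\to\R^3$ \emph{taut} if it satisfies (S3) and $\sum_l|\partial_lu|\le\mu$ almost everywhere. Taut maps are uniformly Lipschitz on $B$ and on $A_i$, and we extend them to the two closures separately. By Lemma \ref{weave}, the map $v_i$ of (K4) is taut.

\begin{lemma}\label{cage}
There are $\Lambda>0$ and a translation-invariant set $\Cg_i$ of taut maps, containing $v_i$, that is compact modulo translations and open among taut maps in the uniform topology. For $u\in\Cg_i$, the images of $A_i$ and of the outer boundary of $B$ are at distance at least $1/\Lambda$.
\end{lemma}
\begin{proof}
A taut map has $|\det\nabla u|\le(\mu/3)^3$. By (S3) and the area formula, for almost every $y$,
\[ \sum_{u(x)=y}\frac1{|\det\nabla u(x)|}\le\frac1{\pi\mu}.\]
So almost every point has at most
\[ \frac{\mu^2}{27\pi}\le\frac{144}{27\pi}<2\]
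preimages. Thus the material is too dense to overlap itself.

Extend $u|_B$ to a Lipschitz map $\tilde u$ from $[-2,2]^3$ into the closed convex hull of $u(B)$. Put $\psi(x)=\min(1,2-|x|_\infty)$ and
\[ V(y)=\sum_{\tilde u(x)=y}\psi(x)\sgn\det\nabla\tilde u(x).\]
For a smooth, compactly supported vector field $X$, the area formula and the identity $\dv\cof\nabla\tilde u=0$ give
\[ \int V\dv X\,dy=-\int_B(X\circ u)\cdot(\cof\nabla u)\nabla\psi\,dx .\]
By (S3), the right side is at most $\Lambda\int|X|$ in absolute value, for a uniform $\Lambda$. Hence $V$ has a $\Lambda$-Lipschitz representative, and it vanishes outside the convex hull of $u(B)$. Since cofactors are weakly continuous, the same formula shows that $V$ depends continuously on $u$ in the uniform topology.

For almost every $x\in A_i$, the point $u(x)$ has no preimage in $B$, so $V(u(x))\in\Z$. For almost every $x\in B$, it has no other preimage in $B$, so $V(u(x))\in\pm\psi(x)+\Z$. By continuity, $V\circ u$ is a constant integer on $A_i$, and also on the outer boundary of $B$. Both integers are locally constant functions of $u$.

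Let $\Cg_i$ be the set of taut maps for which the first integer is nonzero and the second is zero. It is open and closed. For its members $u(A_i)$ lies in the convex hull of $u(B)$, so it is compact modulo translations. The distance bound holds because $V$ is $\Lambda$-Lipschitz. Finally, for $u=v_i$ we have $V\circ\Xi=\pm\psi$ on $[-2,2]^3$, so $v_i\in\Cg_i$.
\end{proof}

For a map $u$ on $\Omega$, put
\[ \Delta_i(u)=\inf_{v\in\Cg_i}\int_{B^w\cup A_i}\min(1,|u-v|)\,dx .\]
This is translation-invariant and continuous under convergence in measure.

\begin{lemma}\label{gap}
There are $\beta,w>0$ and $g_0\in(0,1]$ such that the following hold for each $i$.
\begin{enumerate}
\item[(a)] Whatever the sizes of the windows, no state of excess at most $g_0$ has $\Delta_i(u)=\beta$.
\item[(b)] For each $w_i$ there is a $g_i>0$, independent of the other windows, such that every state with $\Delta_i(u)\le\beta$ has excess greater than $g_i$.
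\end{enumerate}
\end{lemma}
\begin{proof}
Take $\beta<a^3/2$. By Lemma \ref{cage} and the uniform Lipschitz bound, we may take $\beta$ so small that every taut map within distance $\beta$ of $\Cg_i$, measured over $B\cup A_i$, belongs to $\Cg_i$.

Consider states $(u_k,\nu_k)$ with $\Delta_i(u_k)\le\beta$ and excess tending to zero, where the tunnel width either is fixed or tends to zero. By (S2), $\nu_k-\mu\,dx\to0$ in total variation. After translation, $u_k$ is bounded on a subset of definite measure in each of $A_i$ and $B^{1/2}$. By (S1) and compactness in $BV$, a subsequence converges locally in $L^1$ on the cage and on $A_i$. The limit $u$ satisfies (S3) and $\sum_l|D_lu|\le\mu\,dx$.

Suppose (a) fails for arbitrarily small $w$ and $g_0$. We obtain such a limit defined on all of $B\cup A_i$ except a line segment. It extends to a taut map at distance exactly $\beta$ from $\Cg_i$, contrary to the choice of $\beta$. So (a) holds whenever $w$ and $g_0$ are small enough. Fix them.

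Suppose (b) fails. We obtain such a limit on $B^w\cup A_i$ with $\Delta_i(u)\le\beta$. By the second part of (S1), $D_3u$ is absolutely continuous across $S_i$, so the two boundary values of $u$ on the window agree. Choose $v\in\Cg_i$ within distance $2\beta$ of $u$. The map $u-v$ is $2\mu$-Lipschitz on $A_i$ and on the cube of side $a$ beneath it. If $\beta$ is small in terms of $a$ and $\Lambda$, both boundary values of $u-v$ at the center of the window have norm less than $1/(2\Lambda)$. The two boundary values of $v$ there then differ by less than $1/\Lambda$, contradicting Lemma \ref{cage}. This last restriction on $\beta$ does not involve $w$, so we may impose it at the start.
\end{proof}

\section{Local minima of ropelength}

\begin{thm}\label{main}
For every $q\ge1$ there is a $\delta>0$ with the following property. For every knot $J$ there are infinitely many knot types $K$, each having $J$ as a connected summand, for which there are numbers
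\[ \Rop(K)=\ell_0<\ell_1<\dots<\ell_q<L,\]
each at least $1+\delta$ times the one before, and $1$-thick curves $k_0,\dots,k_q$ of type $K$, such that $k_i$ has length $\ell_i$ and minimizes length on an open and closed subset of $\K(L)$.

In particular, $k_1,\dots,k_q$ are local minima of ropelength that are not global minima, and every $1$-thick isotopy from one of them to a shorter curve passes through a curve longer than $L$.
\end{thm}
\begin{proof}
Take $\beta$, $w$ and $g_0$ from Lemma \ref{gap}, and put $E_0=\mu|\Omega|$. For $i=1,\dots,q$ in turn, choose $w_i\le c_0w$ with $C_0w_i^2\le g_{i-1}/4$, and then choose $g_i\le g_{i-1}$ as in Lemma \ref{gap}(b). Apply Proposition \ref{build} with $\e\le g_q/4$, taking $\e$ so small that $\Delta_i(\lambda v_i)<\beta/2$ for every $i$ and every $\lambda\in[1,1+\e]$.

Let $\X$ be the space of positions of $K_n$ with $E\le E_0+g_0$, up to translation. Dilation by $1/r$ identifies it with $\K(L)$, where $K=K_n$ and $L=(E_0+g_0)/r^3$. Let $\X_i\subset\X$ consist of the curves that have a marking and a placement $u$ with $\Delta_i(u)<\beta$. We take $n$ large. \\

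\textbf{Claim 1}: \emph{$\X_i$ is open and closed in $\X$.} For placements of curves in $\X$, the quantity $|\Delta_i(u)-\beta|$ is bounded away from zero as $n\to\infty$. Otherwise Proposition \ref{limit} would give a state contradicting Lemma \ref{gap}(a). By Lemma \ref{place}(b), the sign of $\Delta_i(u)-\beta$ therefore depends only on the marked position. By Lemma \ref{place}(c), membership in $\X_i$ is locally constant. \\

\textbf{Claim 2}: \emph{The minimum of $E$ on $\X_i$ lies between $E_0+g_i$ and $E_0+g_{i-1}/2$.} A ball containing a tie carries it. So by (K4), $\gamma^i$ has a placement that approaches $\lambda v_i$ on $B^w\cup A_i$. Also $E(\gamma^i)\le E_0+g_{i-1}/2$. Hence $\gamma^i\in\X_i$, and the minimum exists by compactness. If the lower bound failed for infinitely many $n$, Proposition \ref{limit} would give a state contradicting Lemma \ref{gap}(b). \\

The minimum of $E$ on all of $\X$ is at most $E(\gamma^0)\le E_0+g_q/4$. Let $k_0,k_1,\dots,k_q$ be minimizers on $\X,\X_q,\dots,\X_1$, in that order, dilated by $1/r$. The corresponding values of $E$, followed by $E_0+g_0$, increase by at least $g_q/2$ at each step. So we may take
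\[ \delta=\frac{g_q}{2(E_0+1)},\]
which depends on neither $J$ nor $n$. Finally, Proposition \ref{limit} and (S2) give $\liminf r^3\Rop(K_n)\ge E_0$. Thus $\Rop(K_n)\to\infty$, and infinitely many knot types occur.
\end{proof}

The theorem answers Question A. Letting out some slack answers Question B.

\begin{cor}
Gordian pairs of knots exist. For every $q$ there are a $\delta>0$ and infinitely many knot types having $q+1$ positions of unit thickness and a common length $\ell$, no two of which are isotopic through $1$-thick curves of length at most $(1+\delta)\ell$.
\end{cor}
\begin{proof}
Dilate each curve $k_i$ of Theorem \ref{main} to length $\ell=\ell_q$. Dilation keeps it $1$-thick and is a path in $\K(L)$. For $i<j$, the open and closed set on which $k_j$ minimizes length does not contain the shorter curve $k_i$. So the dilated curves lie in different components of $\K(L)$, and $L\ge(1+\delta)\ell$.
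\end{proof}

\end{document}
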